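\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\newtheorem*{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{conj}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\K}{\mathbb K}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ql}{\mathbb Q_\ell}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bG}{\mathbb G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\sH}{\mathsf H}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\ord}{\operatorname{ord}}

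\begin{document}

\title{\bf Compactifications of affine space with smooth boundary\\ over fields of any characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A conjecture going back to Hirzebruch and van de Ven says that the only smooth compactification of affine space with smooth boundary is projective space, with a hyperplane at infinity. Li and Zhou \cite{LZ} recently proved it for K\"ahler compactifications of $\C^n$. They use symplectic homology, so their proof is valid only over the complex numbers.

\smallskip

This paper proves the conjecture for algebraic varieties over any field, in all dimensions: if $X$ is a smooth complete variety and $D\subset X$ is a smooth closed subvariety with $X\setminus D\cong\bA^n$, then $(X,D)\cong(\bP^n,\bP^{n-1})$.

\smallskip

We filter the truncated formal loops in $\bA^n$ by their order of contact with $D$, and compute the $\ell$-adic cohomology of each step. A linear subspace lies between two terms of this filtration, and this forces $X$ to have Fano index $n+1$.
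\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

We begin with the history of the problem and the statement of the main result, and then describe the contents of the sections.

\begin{center}\textbf{Notations and conventions}\end{center}

Let $\K$ be an algebraically closed field of any characteristic. A \emph{variety} is an integral separated $\K$-scheme of finite type. Subvarieties may be reducible and carry their reduced structure. Fix a prime $\ell$ invertible in $\K$. We write $H^*$ and $H^*_c$ for \'etale cohomology and \'etale cohomology with compact supports, with coefficients in $\Ql$, and we omit Tate twists. We put $O=\K[[t]]$ and write $\ord$ for the $t$-adic valuation of $\K((t))$. A \emph{loop} in $\bA^n$ is an element of $\K((t))^n$.

A \emph{smooth compactification} of $\bA^n$ is a pair $(X,D)$, where $X$ is a smooth complete variety and $D\subset X$ is a closed subvariety with $X\setminus D\cong\bA^n$. It has \emph{smooth boundary} if $D$ is smooth.

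\begin{center}\textbf{Historical overview}\end{center}

In 1954, Hirzebruch \cite{Hir} asked for a classification of the compactifications of $\C^n$ with second Betti number one. For $n\ge3$ projective space is not the only example. For instance, the complement of a tangent hyperplane section in a smooth quadric is an affine space. In this example the boundary is singular, and it was conjectured that $(\bP^n,\bP^{n-1})$ is the only compactification with smooth boundary. Low-dimensional cases were settled by van de Ven \cite{Ven}, Brenton and Morrow \cite{BM} and Fujita \cite{Fuj}.

\smallskip

For projective $X$ it has long been known where the difficulty lies. Elementary topology shows that $X$ and $D$ have the cohomology of projective spaces and that $K_X$ is a multiple of $D$. By the theorem of Kobayashi and Ochiai \cite{KO}, it remains to show that this multiple is $-(n+1)$.

\smallskip

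In 2024, Li and Zhou \cite{LZ} did this in all dimensions, for compactifications of $\C^n$ whose boundary is a K\"ahler submanifold. They compute the $S^1$-equivariant positive symplectic homology of the complement in two ways: from the symplectic topology of $\C^n$, and from the closed Reeb orbits on the unit normal bundle of $D$. A different approach, through Hodge theory and identities between Chern numbers, is due to Peternell \cite{Pet} for even $n$ and to P.~Li and Peternell \cite{LP} for $n\not\equiv3\pmod4$.

\smallskip

Neither method applies in positive characteristic. The first rests on Floer theory. The second reads the Hodge numbers of $X$ and $D$ off their Betti numbers, which cannot be done in characteristic $p$. Nor is it known in advance that the pair $(X,D)$ lifts to characteristic zero.

\begin{center}\textbf{The main result and its implications}\end{center}

\begin{mainthm}
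Over an algebraically closed field of any characteristic, every smooth compactification of $\bA^n$ with smooth boundary is isomorphic to $(\bP^n,\bP^{n-1})$.
\end{mainthm}

To our knowledge this is new in positive characteristic, apart from low dimensions. In characteristic zero it follows from \cite{LZ}, and we obtain a short algebraic proof. The theorem extends at once to arbitrary fields and base schemes (Corollary \ref{cor:family}). So nontrivial forms of affine space over imperfect fields have no smooth compactification with smooth boundary, and the same holds for affine fibrations which are not locally trivial.

\smallskip

The idea is as follows. Write $K_X\sim-(a+1)D$. Every loop in $\bA^n$ extends to an arc in $X$, and so has an order of contact with $D$. Modulo a high power of $t$, the loops of contact order at most $r$ form an affine variety $Y_r$. After a shift of degrees which is independent of $r$, we show:
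\begin{itemize}
\item[$(a)$] $Y_0$ has compactly supported cohomology in degree $0$ only;
\item[$(b)$] $Y_r\setminus Y_{r-1}$ has compactly supported cohomology exactly in degrees $2(ra-n)+1$ and $2ra$;
\item[$(c)$] for a suitable $d$, some linear subspace lies between $Y_1$ and $Y_d$.
\end{itemize}
By $(c)$, the classes of degree at most $0$ on $Y_0$ and $Y_1$ must cancel against classes from later steps. By $(a)$ and $(b)$, this is possible only if $a=n$. A theorem of Kachi and Koll\'ar \cite{KK} then identifies $X$.

\smallskip

The plan of finding $a$ by computing one invariant in two ways is that of Li and Zhou. Our strata $Y_r\setminus Y_{r-1}$ take the place of their families of Reeb orbits. That contact loci of arcs should behave like Floer homology was proposed by Budur, Fern\'andez de Bobadilla, L\^e and Nguyen \cite{BBLN}, and spaces of formal loops were studied by Kapranov and Vasserot \cite{KV}. The proof of $(b)$ adapts the key lemma behind the change of variables formula of Kontsevich and Denef--Loeser \cite[Lemma 3.4]{DL}.

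\begin{center}\textbf{Outstanding problems and recent research}\end{center}

Over $\C$, the theorem of \cite{LZ} allows the complement to be merely biholomorphic to $\C^n$, whereas we use an algebraic isomorphism. We do not settle the conjecture for non-K\"ahler complex manifolds, nor for algebraic spaces which are not schemes. Orbifold compactifications of $\C^n$ are studied by symplectic methods in \cite{LZ} and by Gathercole and Simeonov \cite{GS}. We do not treat them here.

\begin{center}\textbf{Outline of the paper}\end{center}

Section \ref{sec:background} collects the elementary properties of a compactification with smooth boundary and of the cone over it. Section \ref{sec:main} states and proves the main results. Subsection \ref{sec:filtration} defines the filtration, \S\ref{sec:strata} computes the cohomology of its strata, and \S\ref{sec:index} determines the index. Section \ref{sec:implications} gives the version over a base scheme and some questions.

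\section{Compactifications of affine space: background material}
\label{sec:background}

The main theorem is clear for $n=1$. From now on $n\ge2$, and $(X,D)$ is a smooth compactification of $\bA^n=\Spec\K[x_1,\dots,x_n]$ with smooth boundary.

\subsection{The boundary divisor}

Over $\C$ the next lemma is classical, see \cite{Ven,BM}.

\begin{lem}\label{lem:boundary}
The boundary $D$ is an irreducible ample divisor which generates $\Pic X$. Moreover $H^*(D)=\Ql[h]/(h^n)$, where $h=c_1(\cO_X(D)|_D)$.
\end{lem}

\begin{proof}
The group $H^j_c(\bA^n)$ vanishes for $j\neq2n$, so restriction
\begin{equation}\label{eq:restr}
H^j(X)\longrightarrow H^j(D)\quad\text{is an isomorphism for }j\le2n-2 .
\end{equation}
In particular $D$ is connected, hence irreducible. The complement of an affine open subset of a variety has pure codimension one, so $D$ is a divisor. It generates $\Pic X$ because $\Pic\bA^n=0$.

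Let $U\subset X$ be a nonempty affine open subset. Its complement is a nonzero effective divisor $E$, and $E\sim jD$ for some $j\in\Z$. We have $j>0$, as otherwise $E-jD$ would be a nonzero effective principal divisor on a complete variety. Thus $X$ is covered by affine open sets which are nonvanishing loci of sections of positive powers of $\cO_X(D)$. So $D$ is ample.

Since $H^j(\bA^n)=0$ for $j>0$, the Gysin sequence of the smooth pair $(X,D)$ shows that $H^1(X)=0$, and that $H^{j-2}(D)\to H^j(X)$ is an isomorphism for $j\ge2$. Composing with \eqref{eq:restr}, we find that $H^1(D)=0$ and that multiplication by $h$ is an isomorphism $H^{j-2}(D)\to H^j(D)$ for $2\le j\le 2n-2$.
\end{proof}

\begin{dfn}\label{dfn:a}
Let $dx=dx_1\wedge\dots\wedge dx_n$. Define $a\in\Z$ by requiring the divisor of $dx$ on $X$ to be $-(a+1)D$. Thus $K_X\sim-(a+1)D$. Nothing is assumed about the sign of $a$.
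\end{dfn}

We will use the following extension of the Kobayashi--Ochiai theorem.

\begin{thm}[Kachi and Koll\'ar \cite{KK}]\label{thm:KK}
Let $X$ be a smooth projective variety of dimension $n$ over an algebraically closed field of any characteristic, and let $H$ be an ample divisor with $-K_X\sim(n+1)H$. Then $X\cong\bP^n$.
\end{thm}

\subsection{The cone over $X$}

Let $R=\bigoplus_{j\ge0}R_j$ with $R_j=H^0(X,\cO_X(jD))$, and let $C$ be the complement of the vertex in $\Spec R$. As $D$ is ample, $C\to X$ is the $\bG_m$-torsor obtained by removing the zero section from the total space of $\cO_X(-D)$. Let $s\in R_1$ be the canonical section, regarded as a function on $C$. Then
\[
s^{-1}(1)=\bA^n,\qquad C\setminus s^{-1}(0)=\bG_m\times\bA^n ,
\]
and $P:=s^{-1}(0)$ is a $\bG_m$-torsor over $D$. Restriction to $s^{-1}(1)$ identifies $R_j$ with the space of polynomials in $x_1,\dots,x_n$ which have a pole of order at most $j$ along $D$.

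\begin{lem}\label{lem:cone}
\begin{itemize}
\item[\bf(a)] The morphism $s:C\to\bA^1$ is smooth, and the relative form $s^a\,dx$ on $\bG_m\times\bA^n$ extends to a generator of $\Omega^n_{C/\bA^1}$.
\item[\bf(b)] $H^j_c(P)=\Ql$ for $j=1$ and $j=2n$, and $H^j_c(P)=0$ otherwise.
\end{itemize}
\end{lem}

\begin{proof}
(a) Let $g$ be a local equation of $D$ in $X$, and $\lambda$ the corresponding invertible fibre coordinate on $C$, so that $s=\lambda g$. This function is smooth because $D$ is smooth. Write $dx=g^{-a-1}\eta$, where $\eta$ is a local generator of $\Omega^n_X$. Then
\[
ds\wedge s^a\,dx=\lambda^a\,d\lambda\wedge\eta ,
\]
which generates $\Omega^{n+1}_C$. Since $ds\wedge-$ is an isomorphism $\Omega^n_{C/\bA^1}\to\Omega^{n+1}_C$, the claim follows.

(b) The variety $P$ is the complement of the zero section in a line bundle on $D$ with first Chern class $-h$. So there is a long exact sequence
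\[
\cdots\longrightarrow H^j_c(P)\longrightarrow H^{j-2}(D)\xrightarrow{\ -h\ }H^j(D)\longrightarrow H^{j+1}_c(P)\longrightarrow\cdots .
\]
By Lemma \ref{lem:boundary}, multiplication by $h$ has cokernel $H^0(D)$ and kernel $H^{2n-2}(D)$.
\end{proof}

\section{The main results}
\label{sec:main}

We will prove:

\begin{thm}\label{thm:index}
Let $(X,D)$ be a smooth compactification of $\bA^n$ over $\K$ with smooth boundary. Then $K_X\sim-(n+1)D$.
\end{thm}

By Lemma \ref{lem:boundary} the divisor $D$ is ample, so Theorem \ref{thm:KK} gives $X\cong\bP^n$. The relation $-K_X\sim(n+1)D$ then says that $D$ is a hyperplane. This proves our main theorem:

\begin{thm}\label{thm:main}
Let $\K$ be an algebraically closed field of any characteristic. Every smooth compactification of $\bA^n$ over $\K$ with smooth boundary is isomorphic to $(\bP^n,\bP^{n-1})$, where $\bP^{n-1}$ is a hyperplane.
\end{thm}

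The proof of Theorem \ref{thm:index} occupies \S\ref{sec:filtration}--\S\ref{sec:index}.

\subsection{The filtration by contact order}
\label{sec:filtration}

As $X$ is complete, a loop $\gamma\in\K((t))^n$ extends uniquely to an arc $\Spec O\to X$. Let $\delta(\gamma)\ge0$ be the order of the pullback of $D$ along this arc.

Choose $e\ge1$ such that $\cO_X(eD)$ is globally generated and $x_1,\dots,x_n\in R_e$. Let $u_1,\dots,u_M$ be a basis of $R_e$, regarded as polynomials in $x_1,\dots,x_n$, and let $d\ge1$ be the largest of their degrees. Global generation gives
\begin{equation}\label{eq:delta}
e\,\delta(\gamma)=\max_i\bigl(-\ord u_i(\gamma)\bigr).
\end{equation}
Since the $x_j$ are linear combinations of the $u_i$, and the $u_i$ have degree at most $d$, we get
\begin{equation}\label{eq:compare}
\delta(\gamma)\le r\ \Longrightarrow\ \gamma\in t^{-er}O^n,
\qquad\qquad
\gamma\in t^{-e}O^n\ \Longrightarrow\ \delta(\gamma)\le d .
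\end{equation}
Also, $\delta(\gamma)=0$ if and only if $\gamma\in O^n$.

Put $m=ed$, and put $c_r=nm-ra$ for $1\le r\le d$. Fix an integer $N$ with
\begin{equation}\label{eq:N}
N\ge dm\qquad\text{and}\qquad N>2c_r\quad\text{for }1\le r\le d .
\end{equation}
The whole argument takes place in the finite-dimensional affine space
\[
V=(t^{-m}O/t^NO)^n .
\]
If two loops in $t^{-m}O^n$ agree modulo $t^N$, then the values of $u_i$ on them agree modulo $t^{N-(d-1)m}$. So the coefficients of the negative powers of $t$ in $u_i(\gamma)$ are polynomial functions on $V$. By \eqref{eq:delta}, the function $\delta$ is well defined on $V$ and its sublevel sets are closed.

\begin{dfn}\label{dfn:Y}
For $0\le r\le d$, let $Y_r\subset V$ be the closed subvariety $\{\delta\le r\}$. For $1\le r\le d$, put $S_r=Y_r\setminus Y_{r-1}$. Let $B\subset V$ be the linear subspace $(t^{-e}O/t^NO)^n$. For a locally closed subvariety $W\subset V$, write
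\[
\sH^j(W)=H_c^{\,j+2nN}(W).
\]
\end{dfn}

By \eqref{eq:compare} we have closed embeddings
\begin{equation}\label{eq:sandwich}
Y_0\subset Y_1\subset B\subset Y_d .
\end{equation}
Here $Y_0=(O/t^NO)^n$ and $B$ are affine spaces of dimensions $nN$ and $nN+ne$. Hence $\sH^*(Y_0)$ is $\Ql$ placed in degree $0$, and $\sH^*(B)$ is $\Ql$ placed in degree $2ne>0$.

\subsection{Cohomology of the strata}
\label{sec:strata}

\begin{prop}\label{prop:strata}
For $1\le r\le d$ we have $\sH^j(S_r)\cong H_c^{\,j-2(ra-n)}(P)$. Thus $\sH^j(S_r)$ is nonzero if and only if
\[
j=2(ra-n)+1\qquad\text{or}\qquad j=2ra .
\]
\end{prop}

\begin{proof}
The second statement follows from the first and Lemma \ref{lem:cone}(b). Fix $r$, and write $c=c_r$ and $L=m+N$. Multiplication by $t^m$ identifies $V$ with $(O/t^LO)^n$. We will construct a variety which is an iterated affine bundle over $P$ and also a vector bundle over $S_r$.

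\smallskip

\noindent\emph{Step 1: a smooth model.} Let
\[
\cU=\{s=t^r\}\subset C\times\Spec O .
\]
By Lemma \ref{lem:cone}(a), $\cU$ is smooth over $O$ of relative dimension $n$. Its special fibre is $P$. The action of $t^{-r}\in\bG_m(\K((t)))$ on $C$ identifies its generic fibre with $\bA^n_{\K((t))}$.

The map $z\mapsto\gamma=t^{-r}\cdot z$ is a bijection from $\cU(O)$ to the set of loops with $\delta(\gamma)=r$. Indeed, the arc in $X$ defined by a loop $\gamma$ lifts to $C$, uniquely up to $O^\times$. On any lift the function $s$ has order $\delta(\gamma)$. So a lift with $s=t^r$ exists exactly when $\delta(\gamma)=r$, and it is then unique.

Let $\tilde x_j$ be the function of degree $e$ on $C$ corresponding to $x_j\in R_e$. As $er\le m$, the functions $t^{m-er}\tilde x_j$ define an $O$-morphism
\[
\varphi:\cU\longrightarrow\bA^n_O,\qquad\varphi(z)=t^m\gamma .
\]
It is an isomorphism on generic fibres, so it is injective on $O$-points. The pullback under $\varphi$ of the standard volume form is $t^{nm}dx$. By Lemma \ref{lem:cone}(a), the form $t^{ra}dx$ generates $\Omega^n_{\cU/O}$. Therefore
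\begin{equation}\label{eq:jac}
\det(d\varphi)=t^{c}\cdot(\text{a unit})\quad\text{everywhere on }\cU .
\end{equation}
In particular $c\ge0$. By \eqref{eq:N} we have $L>2c$.

\smallskip

\noindent\emph{Step 2: jets.} For $q\ge1$ let $G_q$ be the $\K$-scheme with $G_q(A)=\cU(A[t]/t^q)$ for $\K$-algebras $A$. Then $G_1=P$. Since $\cU$ is smooth over $O$, each truncation map $G_{q+1}\to G_q$ is a torsor under a vector bundle of rank $n$. So $G:=G_L$ is smooth, and
\begin{equation}\label{eq:GP}
H^j_c(G)\cong H_c^{\,j-2n(L-1)}(P).
\end{equation}
The morphism $\varphi$ induces a morphism $G\to V$. Every $\K$-point of $G$ lifts to $\cU(O)$, so the image is $S_r$. As $G$ is reduced, we obtain a morphism $\pi:G\to S_r$.

\smallskip

\noindent\emph{Step 3: $\pi$ has a section.} Let $\Spec A\subset S_r$ be an affine open subset. Let $\gamma\in A[t,t^{-1}]^n$ be the tautological loop, represented by Laurent polynomials with exponents in $[-m,N-1]$. The point $t^r\cdot\gamma$ of $C$ is given by the ring homomorphism
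\[
R\longrightarrow A[t,t^{-1}],\qquad u\longmapsto t^{rj}u(\gamma)\quad\text{for }u\in R_j ,
\]
which sends $s$ to $t^r$. At each $\K$-point of $\Spec A$ it specializes to the $O$-point of $\cU$ described in Step 1. So the coefficients of the negative powers of $t$ vanish at all $\K$-points. They are therefore zero, as $A$ is reduced.

We thus have a morphism $\Spec A[t]/t^L\to\Spec R$. It misses the vertex, because it does so at each closed point. Hence it is an $A$-point of $G$. The construction commutes with localization, so it defines a morphism $\sigma:S_r\to G$ with $\pi\circ\sigma=\mathrm{id}$.

\smallskip

\noindent\emph{Step 4: the fibres of $\pi$.} We claim that for $z,z'\in\cU(O)$,
\begin{equation}\label{eq:hensel}
\varphi(z)\equiv\varphi(z')\bmod t^L\quad\Longrightarrow\quad z\equiv z'\bmod t^{L-c}.
\end{equation}
This is the argument of \cite[Lemma 3.4]{DL}. Choose \'etale coordinates on $\cU$ centred at $z$. They identify the $O$-points congruent to $z$ modulo $t$ with $tO^n$. Let $J$ be the Jacobian matrix of $\varphi$ at $z$. For $v\in O^n$ we have
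\[
\varphi(z+t^{L-c}v)=\varphi(z)+t^{L-c}Jv+t^{2(L-c)}Q(v),
\]
where $Q$ is a power series with coefficients in $O$ which converges on $O^n$. Write $\varphi(z')=\varphi(z)+t^Lb$. The equation $\varphi(z+t^{L-c}v)=\varphi(z')$ reads
\[
v=t^cJ^{-1}\bigl(b-t^{L-2c}Q(v)\bigr).
\]
By \eqref{eq:jac} the matrix $t^cJ^{-1}$ has entries in $O$, and $L>2c$. So the right hand side is a contraction of $O^n$, and there is a solution $v$. As $\varphi$ is injective on $O$-points, $z'=z+t^{L-c}v$. This proves \eqref{eq:hensel}.

\smallskip

\noindent\emph{Step 5: $G$ is a vector bundle of rank $c$ over $S_r$.} Since $2(L-c)\ge L$, the truncation $G\to G_{L-c}$ is a torsor under the vector bundle whose fibre at $z$ is $z^*T_{\cU/O}\otimes(t^{L-c}O/t^LO)$. Let
\[
T=\bigl\{(y,z)\in S_r\times G\ :\ z\equiv\sigma(y)\bmod t^{L-c}\bigr\}
\]
be its pullback to $S_r$. The section $\sigma$ makes $T$ a vector bundle on $S_r$. For $w\in T_y$, the image of $\sigma(y)+w$ in $V$ is $y+\Psi_y(w)$, where $\Psi:T\to S_r\times V$ is the map of vector bundles induced by $d\varphi$.

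Let $t^{k_1},\dots,t^{k_n}$ be the elementary divisors of $d\varphi$ at a lift of $\sigma(y)$ to $\cU(O)$. By \eqref{eq:jac} we have $\sum k_i=c$, so each $k_i\le c$. Multiplication by $t^{k_i}$ on $t^{L-c}O/t^LO$ has a kernel of dimension $k_i$. Hence $\ker\Psi_y$ has dimension $c$ for every $y$. As $S_r$ is reduced,
\[
E=\ker\Psi=\{(y,z)\in T:\pi(z)=y\}
\]
is a vector bundle of rank $c$ on $S_r$.

By \eqref{eq:hensel}, the morphism $G\to S_r\times G$, $z\mapsto(\pi(z),z)$, sends $\K$-points into $E$. As $G$ is reduced, it factors through $E$, and it is inverse to the projection $E\to G$. So $G\cong E$, and
\[
H_c^j(S_r)\cong H_c^{\,j+2c}(G).
\]
Combining this with \eqref{eq:GP} and substituting $c=nm-ra$ and $L=m+N$, we obtain
\[
\sH^j(S_r)\cong H_c^{\,j+2nN+2c-2n(L-1)}(P)=H_c^{\,j-2(ra-n)}(P).\qedhere
\]
\end{proof}

\begin{ex}
For $(\bP^n,\bP^{n-1})$ we have $a=n$, and we can take $e=d=1$. Then $S_1=(\bA^n\setminus0)\times\bA^{nN}$, so $\sH^*(S_1)$ lives in degrees $1$ and $2n$. In $Y_1=B$, the class of degree $1$ cancels the class of $Y_0$.
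\end{ex}

\subsection{Computation of the index}
\label{sec:index}

\begin{lem}\label{lem:cancel}
Let $q\in\{0,1\}$ and $j\le0$. If $\sH^j(Y_q)\neq0$, then $\sH^{j+1}(S_r)\neq0$ for some $r$ with $q<r\le d$.
\end{lem}

\begin{proof}
Consider the exact sequence
\[
\sH^j(Y_d)\longrightarrow\sH^j(Y_q)\longrightarrow\sH^{j+1}(Y_d\setminus Y_q).
\]
By \eqref{eq:sandwich}, the first map factors through $\sH^j(B)=0$. So the second map is injective, and $\sH^{j+1}(Y_d\setminus Y_q)\ne0$. The variety $Y_d\setminus Y_q$ is filtered by closed subvarieties with successive differences $S_{q+1},\dots,S_d$. By the exact sequences for compactly supported cohomology, $\sH^{j+1}$ cannot vanish on all of these.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:index}]
We must show that $a=n$.

Since $\sH^0(Y_0)\neq0$, Lemma \ref{lem:cancel} gives $r\ge1$ with $\sH^1(S_r)\neq0$. By Proposition \ref{prop:strata}, the only odd degree in which $S_r$ has cohomology is $2(ra-n)+1$. Hence $ra=n$, and so
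\[
0<a\le n .
\]

Suppose that $a<n$, and put $j=2(a-n)+1<0$. Then $\sH^j(S_1)\neq0$ by Proposition \ref{prop:strata}. Since $\sH^{j-1}(Y_0)=\sH^j(Y_0)=0$, the natural map $\sH^j(S_1)\to\sH^j(Y_1)$ is an isomorphism. So $\sH^j(Y_1)\ne0$, and Lemma \ref{lem:cancel} gives $r'\ge2$ with $\sH^{j+1}(S_{r'})\neq0$. The degree $j+1$ is even, so Proposition \ref{prop:strata} gives $j+1=2r'a$. This is impossible, because $j+1\le0$ and $a>0$. Therefore $a=n$.
\end{proof}

\begin{rem}
The smoothness of $D$ enters through Lemma \ref{lem:cone}. If $D$ is singular, then the scheme $\cU$ of Step 1 need not be smooth over $O$, and the arcs through singular points of $D$ contribute further cohomology to the strata. This is consistent with the quadric compactification, for which $a=n-1$.
\end{rem}

\section{Implications and conjectures}
\label{sec:implications}

\subsection{Arbitrary fields and families}

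Since Theorem \ref{thm:main} holds in every characteristic, it gives a statement over any base.

\begin{cor}\label{cor:family}
Let $S$ be a noetherian scheme, $f:X\to S$ a smooth proper morphism of schemes with geometrically connected fibres, and $D\subset X$ a relative effective Cartier divisor which is smooth over $S$. Suppose that every geometric fibre of $X\setminus D\to S$ is isomorphic to $\bA^n$, with $n\ge1$. Then, Zariski locally on $S$, the pair $(X,D)$ is isomorphic to $(\bP^n_S,\bP^{n-1}_S)$. In particular $X\setminus D\to S$ is Zariski locally trivial.
\end{cor}

\begin{proof}
By Theorem \ref{thm:main}, every geometric fibre of $(X,\cO_X(D))$ is isomorphic to $(\bP^n,\cO(1))$. By cohomology and base change, $\mathcal E=f_*\cO_X(D)$ is locally free of rank $n+1$, its formation commutes with base change, and $f^*\mathcal E\to\cO_X(D)$ is surjective. The resulting morphism $X\to\bP(\mathcal E)$ of smooth proper $S$-schemes is an isomorphism on fibres, hence an isomorphism. The section of $\mathcal E$ defining $D$ vanishes on no fibre, so it is locally part of a basis.
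\end{proof}

Taking for $S$ the spectrum of a field, we see that Theorem \ref{thm:main} holds over any field, and that it is enough for $X\setminus D$ to become an affine space over the algebraic closure. Over an imperfect field one cannot replace `smooth' by `regular' in this last statement. Counterexamples are given by the regular completions of the nontrivial forms of the affine line studied by Russell \cite{Rus}.

\subsection{Further questions}

Fujita \cite{Fuj} conjectured over $\C$ that only the homology of the complement should matter. The analogue over $\K$ is the following.

\begin{conj}
Let $X$ be a smooth projective variety of dimension $n$ over $\K$, and $D$ a smooth ample divisor such that $X\setminus D$ has trivial Picard group and the $\ell$-adic cohomology of a point. Then $(X,D)\cong(\bP^n,\bP^{n-1})$.
\end{conj}

Our proof does not give this, because the linear subspace $B$ in \eqref{eq:sandwich} comes from the coordinates on $\bA^n$.

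\smallskip

Ampleness of $D$ was used to show that the sets $Y_r$ are closed and to construct the section $\sigma$. Lemma \ref{lem:boundary} deduces it from the existence of affine neighbourhoods, which may fail for algebraic spaces.

\begin{quest}
Does Theorem \ref{thm:main} hold when $X$ is a smooth proper algebraic space?
\end{quest}

\end{document}
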